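\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[mathscr]{eucal}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Ga}{\mathrm{Gal}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fN}{\mathfrak{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Line bundles and ideal classes]{The specialization of line bundles on arithmetic varieties to ideal classes, and some applications}
\author{Claude}
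\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nontrivial line bundle on a normal scheme, proper and flat over $\Z$, pulls back to a nontrivial ideal class at some algebraic point. This answers a question of Agboola and Pappas in all dimensions. One point can be made to work for finitely many line bundles at once. As an application, every geometrically integral variety over a number field $K$ has a point in a finite extension in which no nontrivial ideal class of $K$ capitulates.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $\cX$ be an \emph{arithmetic variety}, i.e. a normal integral scheme that is proper and flat over $\Z$, and let $X$ be its generic fiber. If $L$ is a number field, a point $P \in X(L)$ extends to a morphism $\Spec \cO_L \to \cX$. Pulling back along it gives the \emph{specialization homomorphism}
$$
\spc_P \colon \Pic(\cX) \longrightarrow \Cl(L)
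$$
to the ideal class group. For a closed point $P$ we take $L$ to be the residue field. Agboola and Pappas \cite{AP} asked whether every nontrivial line bundle has a nontrivial specialization. The main result of this paper is an affirmative answer.

\begin{thm}\label{T:Main}
Let $\cL_1, \ldots, \cL_r$ be nontrivial line bundles on an arithmetic variety $\cX$. Then the closed points $P \in X$ such that $\spc_P(\cL_j) \neq 0$ for all $j$ form a Zariski-dense set.
\end{thm}

The first partial results are in \cite{AP}. Gillibert and Levin \cite{GL} studied torsion line bundles and used them to construct large class groups. Gillibert \cite{Gil}, extending a theorem of Soleng \cite{Sol} on elliptic curves, treated degree zero line bundles of infinite order on hyperelliptic curves over $\Q$ under a condition on the Weierstrass points. These results control the field $L$, which in \cite{Gil} and \cite{Sol} is imaginary quadratic. We give up this control, and in return need no hypothesis on the variety or on the line bundle. To our knowledge, the general question was open already for curves.\footnote{The papers \cite{AP}, \cite{Gil}, \cite{GL}, \cite{Sol} are described from memory. None of the proofs below depends on them.}

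For line bundles that remain nontrivial on the generic fiber we prove more. Given a finite set $S$ of finite places of a number field $K$ and a finite extension $L/K$, let $\Cl_S(L)$ be the quotient of $\Cl(L)$ by the classes of the primes above $S$.

\begin{thm}\label{T:Generic}
Suppose that $X$ is smooth, projective, geometrically integral and of positive dimension over a number field $K$. Let $\cL_1, \ldots, \cL_r$ be line bundles on $\cX$ that are nontrivial on $X$, and let $S$ be a finite set of finite places of $K$. Then there exist a finite extension $L/K$ and $Q \in X(L)$ such that every $\spc_Q(\cL_j)$ has nonzero image in $\Cl_S(L)$. If $X(K) \neq \emptyset$, the degree $[L:K]$ can be taken prime to any given positive integer.
\end{thm}

The starting point is the argument by which Chernousov, Rapinchuk and Rapinchuk proved the finiteness of unramified relative Brauer groups \cite[Propositions 2.5 and 2.8]{CRR}. They discard finitely many places to kill a Picard group, and compare a given element with a norm that has the same divisor. The discrepancy is a unit, and units fall into finitely many classes modulo $n$th powers. We apply this to the norm of a hypothetical generator of the ideal $\spc_P(\cL)$. As $P$ moves in a linear system on a curve, this norm is known up to a unit of a \emph{fixed} ring, although nothing is known about the units of the residue field of $P$. We then exclude the finitely many possibilities one by one, each at its own auxiliary place, by forcing the residue field to ramify there. This use of ramification comes from genus theory (cf. \cite{RZ}).

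After some preliminaries in \S\ref{S:Prelim}, we prove Theorem \ref{T:Generic} in \S\ref{S:Generic}. Line bundles that are trivial on $X$ are treated in \S\ref{S:Vertical}. They are harder to detect, since a finite extension of $K$ may trivialize them. For these we use Theorem \ref{T:Generic} on a symmetric power of a curve, together with a Sylow reduction as in \cite{CRR}. Some applications are given in \S\ref{S:Appl}.

\section{Norms and ramification}\label{S:Prelim}

\noindent {\bf 1. Divisors and units.} For a number field $K$, let $\Div(K)$ be the free abelian group on the finite places, which we identify with normalized valuations. We write $(a) = \sum v(a) \cdot v$ for the divisor of $a \in K^{\times}$. The completion at $v$, its valuation ring and its residue field are denoted $K_v$, $\cO_v$ and $K^{(v)}$. The ring $\cO_{K,S}$ of $S$-integers has a finitely generated unit group, and it is principal once $S$ is large enough. Chebotarev's theorem gives the following.

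\vskip2mm

(Ch) \emph{If $\ell$ is a prime and $c \in K^{\times}$ is an $\ell$th power in $K_v$ for a set of places $v$ of density one, then $c$ is an $\ell$th power in $K$.}

\vskip2mm

By places and divisors of an \'etale $K$-algebra $A$ we mean those of its factors. We call $A$ \emph{$n$-ramified at $v$} if $n$ divides $e(w \vert v)$ for every place $w$ of $A$ above $v$.

\begin{lemma}\label{L:norm}
Suppose that $v(n) = 0$ and that $A$ is $n$-ramified at $v$. If $a \in A^{\times}$ is a unit at all places above $v$, then $N_{A/K}(a)$ is an $n$th power in $K_v$.
\end{lemma}
\begin{proof}
The residue of $N_{A/K}(a)$ is the product over $w \vert v$ of the $e(w \vert v)$th powers of the norms of the residues of $a$. Now apply Hensel's lemma.
\end{proof}

\noindent {\bf 2. Varieties and models.} In \S\S\ref{S:Prelim}--\ref{S:Vertical}, a \emph{variety} over $K$ is smooth, quasi-projective, geometrically integral and of positive dimension. A \emph{curve} is a projective variety of dimension one. A \emph{model} of a projective variety $X$ is an arithmetic variety with generic fiber $X$; by normality it is an $\cO_K$-scheme. We need two forms of Bertini's theorem.

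\vskip2mm

(B1) \emph{Any finite set of closed points of a variety lies on a closed one-dimensional subvariety} \cite[Theorems 1 and 7]{KA}.

\vskip1mm

(B2) \emph{A nontrivial line bundle $M$ on a projective variety $X$ is nontrivial on some curve in $X$.}

\vskip2mm

\noindent For (B2), suppose $\dim X \geqslant 2$. A smooth hypersurface section $X'$ of large degree is a variety, and $H^0(X, M^{\pm 1}) = H^0(X', M^{\pm 1})$ by \cite[Ch. III, 7.8 and 7.9]{Hart}. A line bundle on $X$ or $X'$ is trivial exactly when both it and its inverse have nonzero sections. So $M$ is nontrivial on $X'$, and we conclude by induction.

Let $\cD$ be a Cartier divisor on a model $\cX$ of $X$, and extend $v$ to an algebraic closure $\overline{K}_v$. For $P \in X(\overline{K}_v)$ outside the support of $\cD$, put
$$
\lambda_{\cD, v}(P) = v(\varphi(P)) \in \Q,
$$
where $\varphi$ is a local equation of $\cD$ at the reduction of $P$. This function is Galois-invariant and locally constant. For $P \in X(L)$ outside the support of $\cD$, the class $\spc_P(\cO(\cD))$ is represented by
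\begin{equation}\label{E:pullback}
P^*\cD = \sum_v \sum_{w \vert v} e(w \vert v)\, \lambda_{\cD, v}(P_w) \cdot w,
\end{equation}
where $P_w$ is the image of $P$ under an embedding $L \to \overline{K}_v$ that induces $w$.

\vskip2mm

\noindent {\bf 3. Ramified members of a linear system.} Let $C$ be a curve of genus $g$ over $K$. Suppose it has a smooth proper model $\cC$ over $\cO_v$, with special fiber $C_v$, and let $\pi$ be a uniformizer of $\cO_v$.

\begin{lemma}\label{L:ram}
Let $\mathscr{H}$ be a line bundle of degree $d > 4g$ on $\cC$. Let $\bar{s}$ be a nonzero section of $\mathscr{H}$ on $C_v$ whose divisor is $nE$, with $n \geqslant 2$. Then $\bar{s}$ has a lift $s \in H^0(\cC, \mathscr{H})$ with the following property. For every $s' \equiv s \ (\mathrm{mod}\ \pi^2)$, the zero scheme of $s'$ is the spectrum of a product of discrete valuation rings, finite over $\cO_v$, whose ramification indices are all divisible by $n$.
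\end{lemma}
\begin{proof}
Since $d > 2g - 2$, all sections lift from $C_v$ to $\cC$. Choose a lift $s_0$ of $\bar{s}$, and trivialize $\mathscr{H}$ at each point $x$ of the support of $E$. Let $\mathfrak{m}_x$ be the maximal ideal of $\cO_{\cC, x}$. As $n \geqslant 2$, we have $s_0 \equiv c_x \pi \ (\mathrm{mod}\ \mathfrak{m}_x^2)$ for some $c_x$ in the residue field of $x$.

Since $d - \deg E \geqslant d/2 > 2g - 2$, there is a section $s_1$ with $s_1(x) = 1 - c_x$ for all these $x$. Set $s = s_0 + \pi s_1$. Then $s' \equiv \pi \ (\mathrm{mod}\ \mathfrak{m}_x^2)$, and $\pi \notin \mathfrak{m}_x^2$ by smoothness. So the zero scheme of $s'$, which is finite and flat over $\cO_v$, is regular. Its ramification indices are the multiplicities of its special fiber $nE$.
\end{proof}

\section{Proof of Theorem \ref{T:Generic}}\label{S:Generic}

\noindent {\bf 1. Reduction of a divisor class.} We use Bogomolov's theorem \cite{Bog}: for an abelian variety over a number field, the image of the Galois group in the automorphism group of the $\ell$-adic Tate module contains an open subgroup of the scalars $\Z_{\ell}^{\times}$. The cocycle computation in the next proof is Sah's lemma.

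\begin{lemma}\label{L:Kummer}
Let $J$ be an abelian variety over $K$, and let $x \in J(K)$ be nonzero. Then $x \notin nJ(K(J[n]))$ for some $n \geqslant 2$.
\end{lemma}
\begin{proof}
Since $J(K)$ is finitely generated, there is a prime $\ell$ with $x \notin \bigcap_j \ell^j J(K)$. Choose $x_j \in J(\overline{K})$ with $x_0 = x$ and $\ell x_{j+1} = x_j$. Let $\kappa(\tau) = (\tau x_j - x_j)_j$ be the resulting cocycle with values in the Tate module $T$.

Suppose that the assertion fails for all $n = \ell^j$. Then $\kappa(\tau) \in \ell^j T$ whenever $\tau$ acts trivially on $T/\ell^j T$. In particular, $\kappa$ factors through the image of the Galois group in $\mathrm{Aut}(T)$. Let $\sigma$ act on $T$ as a scalar $\mu \neq 1$ with $\mu \equiv 1 \ (\mathrm{mod}\ \ell)$. Taking $j = v_{\ell}(\mu - 1)$, we get $\kappa(\sigma) = (\mu - 1)t$ for some $t = (t_j) \in T$. The relation $\kappa(\sigma\tau) = \kappa(\tau\sigma)$ reads
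$$
(\mu - 1)\kappa(\tau) = (\tau - 1)\kappa(\sigma),
$$
so $\kappa(\tau) = (\tau - 1)t$ for all $\tau$. Hence $x_j - t_j \in J(K)$ for all $j$, contrary to the choice of $\ell$.
\end{proof}

For a divisor $D = \sum m_i D_i$ supported on rational points, and a function $\varphi$ that is a unit at these points, write $\varphi(D) = \prod \varphi(D_i)^{m_i}$. A bar denotes reduction modulo $v$.

\begin{lemma}\label{L:pairing}
Let $D = \sum m_i D_i$ be a nonprincipal divisor on a curve $C$, with $D_i \in C(K)$. After replacing $K$ by a finite extension, one can find $n \geqslant 2$ and infinitely many places $v$ of good reduction with the following property. There is a rational function $\varphi$ on $C_v$, a unit at all $\overline{D}_i$, whose divisor is divisible by $n$ and for which $\varphi(\overline{D})$ is not an $n$th power in $K^{(v)}$.
\end{lemma}
\begin{proof}
We first arrange that $\mu_n \subset K$ and that $\overline{D} \notin n\Pic(C_v)$ for infinitely many $v \nmid n$. If $\deg D \neq 0$, take $n > \vert \deg D \vert$ and adjoin $\mu_n$. Otherwise, apply Lemma \ref{L:Kummer} to the class $x$ of $D$ in the Jacobian $J$, and replace $K$ by $K(J[n])$, which contains $\mu_n$. All $n$-division points of $x$ then generate the same nontrivial Galois extension of $K$. Almost every place that does not split completely in it will do.

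For such $v$, choose a character $\Pic(C_v) \to \mu_n$ that is nontrivial on $\overline{D}$. By unramified class field theory \cite[Ch. VI]{Serre} and Kummer theory, it comes from the covering obtained by extracting an $n$th root of a function $\varphi$ whose divisor is divisible by $n$. Multiplying by an $n$th power, we make $\varphi$ a unit at all $\overline{D}_i$. The value of the character on $\overline{D}$ is then $\varphi(\overline{D})^{(q-1)/n}$, where $q = \vert K^{(v)} \vert$. (This is the nondegeneracy of the Tate pairing, cf. \cite{FR}.)
\end{proof}

\noindent {\bf 2. The case of one line bundle.}

\begin{prop}\label{P:one}
Let $\cX$ be a model of a projective variety $X$ over $K$, and let $\cL \in \Pic(\cX)$ be nontrivial on $X$. For every finite $S$, there is a closed point $P \in X$ such that $\spc_P(\cL)$ is nonzero in $\Cl_S(K(P))$.
\end{prop}
\begin{proof}
Assume the contrary. Then $\spc_P(\cL)$ vanishes in $\Cl_S(L)$ for all $L$ and all $P \in X(L)$, and this persists when $S$ is enlarged. By (B2), $\cL$ is nontrivial on a curve $C \subset X$, of genus $g$ say. We use only the map $C \to X$, so we may extend the base field of $C$. Thus we may assume that $\cL$ is represented on $C$ by a divisor $D = \sum_{i=1}^k m_i D_i$ for which the conclusion of Lemma \ref{L:pairing} holds, and that $C$ has a further rational point $D_0$.

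Enlarge $S$ so that $R = \cO_{K,S}$ has the following properties:
\begin{itemize}
\item $R$ is principal and $n \in R^{\times}$;
\item $C$ has a smooth proper model $\cC$ over $R$, which maps to $\cX$;
\item $D_0, \ldots, D_k$ extend to pairwise disjoint sections $\cD_0, \ldots, \cD_k$;
\item $\cL$ pulls back to $\cO(\cD)$, where $\cD = \sum_{i=1}^k m_i \cD_i$.
\end{itemize}
Fix $e > 4g + k$ and put $\mathscr{H} = \cO(ne\cD_0)$.

The group $R^{\times}/R^{\times n}$ is finite. To each of its elements $u$ assign a place $v_u \notin S$ as in Lemma \ref{L:pairing}, with distinct places for distinct $u$. Let $v = v_u$. Taking for $\varphi$ either the function given by the lemma or the constant $1$, we arrange that $\bar{u}\,\varphi(\overline{D})$ is not an $n$th power.

Write $\mathrm{div}(\varphi) = nF$. By Riemann--Roch, there is $h \in H^0(C_v, \cO(F + e\overline{D}_0))$ with $h(\overline{D}_i) = 1$ for $i = 1, \ldots, k$. Then $\varphi h^n$ is a section of $\mathscr{H}$ on $C_v$ with divisor $n(F + e\overline{D}_0 + \mathrm{div}(h))$. Let $f_u$ be the lift of this section given by Lemma \ref{L:ram}.

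The $R$-module $H^0(\cC, \mathscr{H})$ is free of some rank $m \geqslant 2$, and $\mathrm{SL}_m(R)$ surjects onto $\mathrm{SL}_m(R/I)$ for every nonzero ideal $I$. So this module contains a unimodular vector $f$ that is congruent to $f_u$ modulo the square of the prime $v_u$, for every $u$. By construction, $f(D_i)$ is a unit at $v_u$ for $i \geqslant 1$, and
\begin{equation}\label{E:nonpower}
u f(D) \notin K_{v_u}^{\times n} \quad \text{for all } u.
\end{equation}
Since $f$ is unimodular, its zero scheme $\mathscr{Z}$, as a section of $\mathscr{H}$, contains no fiber. Hence $\mathscr{Z}$ is finite and flat over $R$. Its generic fiber is $\Spec A$, where $A$ is an \'etale algebra that is $n$-ramified at every $v_u$.

By our assumption, the pullback of $\cD$ to the normalization of $\mathscr{Z}$ is the divisor of some $a \in A^{\times}$. For $v \notin S$, we compute the local intersection number of $\mathscr{Z}$ and $\cD$ first on $\mathscr{Z}$ and then on the $\cD_i$:
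$$
v(N_{A/K}(a)) = (\mathscr{Z} \cdot \cD)_v = \sum_{i=1}^k m_i\, v(f(D_i)) = v(f(D)).
$$
Thus $N_{A/K}(a) = u f(D)$ with $u \in R^{\times}$. Above $v_u$, the scheme $\mathscr{Z}$ does not meet the support of $\cD$, so $a$ is a unit there. Lemma \ref{L:norm} now contradicts (\ref{E:nonpower}).
\end{proof}

\noindent {\bf 3. Merging several points into one.} The nontriviality of an ideal class is witnessed by an unramified character. We will deform a zero-cycle together with such characters into a single closed point. The method is modeled on Moret-Bailly's construction of integral points \cite{MB}. The next lemma takes care of the real places.

\begin{lemma}\label{L:versal}
Let $G$ be a finite abelian group. There exist a variety $Y$ over $K$ and a $G$-torsor $\eta$ over $Y$ with the following property. For every finite extension $L/K$, the fibers of $\eta$ at the points of $Y(L)$ are exactly the $G$-torsors over $L$ that split at all real places.
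\end{lemma}
\begin{proof}
Let $m = \vert G \vert$. The group $G$ acts freely on the open set $\det(x_{\sigma\tau}) \neq 0$ of the affine space with coordinates $(x_{\sigma})_{\sigma \in G}$. Let $Y_0$ be the quotient. By the normal basis theorem, every $G$-torsor over $L$ is the fiber over some $y \in Y_0(L)$. The trace form of this fiber has the invertible matrix $\Gamma(y) = (\sum_{\rho} x_{\sigma\rho} x_{\tau\rho})_{\sigma, \tau}$. The fiber splits at a real place if and only if $\Gamma(y)$ is positive definite there.

Let $Y$ consist of the pairs $(y, B)$, where $B$ is a $4m \times m$ matrix with $B^t B = \Gamma(y)$. It is smooth over $Y_0$ with geometric fibers $\mathrm{SO}_{4m}/\mathrm{SO}_{3m}$, so it is a variety. Totally positive elements of $L$ are sums of four squares. Diagonalizing $\Gamma(y)$, we see that $y$ lifts to $Y(L)$ exactly when $\Gamma(y)$ is positive definite at all real places.
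\end{proof}

\begin{prop}\label{P:merge}
Let $\cX$ be a model of a projective variety $X$ over $K$, let $S$ be finite (possibly empty), and let $N \geqslant 1$. Let $\cL_1, \ldots, \cL_r \in \Pic(\cX)$, and let $P_1, \ldots, P_m$ $(m \geqslant r)$ be closed points of $X$, not necessarily distinct. Assume that $\spc_{P_j}(\cL_j) \neq 0$ in $\Cl_S(K(P_j))$ for $j \leqslant r$. Then there exist $L$ and $Q \in X(L)$ such that
$$
[L:K] \equiv \sum_{i=1}^m \deg P_i \ (\mathrm{mod}\ N) \quad \text{and} \quad \spc_Q(\cL_j) \neq 0 \ \text{in} \ \Cl_S(L) \ \text{for all} \ j.
$$
Moreover, $Q$ can be taken in any open subset of $X$ that contains one of the $P_i$.
\end{prop}
\begin{proof}
Put $L_i = K(P_i)$. Let $n$ be a multiple of $N$ that annihilates all $\Cl_S(L_i)$, and let $G = (\Z/n\Z)^r$. For $j \leqslant r$, choose a homomorphism $\chi_j \colon \Cl_S(L_j) \to G$, with values in the $j$th factor, that is nonzero on $\spc_{P_j}(\cL_j)$. Put $\chi_i = 0$ for $i > r$. Then
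$$
\gamma_j := \sum_{i=1}^m \chi_i(\spc_{P_i}(\cL_j))
$$
has a nonzero $j$th coordinate. By class field theory, $\chi_i$ corresponds to a $G$-torsor over $L_i$ that is unramified everywhere and splits at the real places and above $S$.

By Lemma \ref{L:versal}, there are distinct closed points $\tilde{P}_i \in X \times Y \times \mathbb{A}^1$ above the $P_i$, with residue fields $L_i$, at which $\eta$ specializes to $\chi_i$. By (B1), they lie on a one-dimensional subvariety $C^0$. Let $C$ be its smooth completion, which maps to $X$.

Write $\cL_j = \cO(\cD_j)$, where the support of $\cD_j$ contains no $P_i$. Let $\Delta \subset C$ be the finite set consisting of $C \setminus C^0$ and the preimages of these supports. For a large integer $e \equiv 1 \ (\mathrm{mod}\ n)$, Riemann--Roch gives a function with polar divisor $e\sum \tilde{P}_i$ that vanishes on $\Delta$. Its inverse is a finite map $h \colon C \to \mathbb{P}^1$ with
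$$
h^{-1}(0) = e \sum \tilde{P}_i \quad \text{and} \quad \Delta \subset h^{-1}(\infty).
$$
For a large finite set $T \supset S$, the affine curve $h^{-1}(\mathbb{A}^1)$ spreads out to a finite scheme $\mathscr{U}$ over $\mathbb{A}^1_{\cO_{K,T}}$. We may assume that $\eta$ extends to $\mathscr{U}$, and that $\mathscr{U}$ maps to the complement in $\cX$ of the supports of the $\cD_j$. So if $t \in \Z$ and $Q \in h^{-1}(t)$, then the fiber of $\eta$ at $Q$ is unramified outside $T$, and $Q^*\cD_j$ is supported above $T$. This applies in particular to the points $\tilde{P}_i$.

By Hilbert's irreducibility theorem \cite[Ch. 9]{Lang}, every nonzero ideal of $\Z$ contains infinitely many $t$ for which $h^{-1}(t)$ is a single reduced closed point $Q$. We take such a $t$ very close to $0$ at all $v \in T$. Avoiding finitely many values of $t$, we also ensure that $Q$ maps into the prescribed open subset of $X$. The residue field $L$ of $Q$ has degree $e \sum \deg P_i$, as required. Let $\chi$ be the fiber of $\eta$ at $Q$.

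Fix $v \in T$. The $\overline{K}_v$-points of $Q$ fall into clusters of $e$ points, one cluster near each $\overline{K}_v$-point of $h^{-1}(0)$. As $\eta$ is finite \'etale, its fiber over a point of a cluster is matched, by proximity, with its fiber over the center. These matchings commute with the Galois action. So each place $w'$ of $L$ above $v$ determines an index $i$ and a place $w$ of $L_i$ with $L_{i,w} \subset L_{w'}$, and the following hold:
\begin{itemize}
\item[(i)] the torsors $\chi$ and $\chi_i$ are isomorphic over $L_{w'}$;
\item[(ii)] $\lambda_{\cD_j, v}(Q_{w'}) = \lambda_{\cD_j, v}(P_{i,w})$ for all $j$;
\item[(iii)] for fixed $(i, w)$, the degrees $[L_{w'} : L_{i,w}]$ add up to $e$.
\end{itemize}
By (i) and Lemma \ref{L:versal}, $\chi$ is unramified everywhere and splits at the real places and above $S$. Hence it defines a homomorphism $\chi \colon \Cl_S(L) \to G$.

By (i) again, $\chi(w') = f(w' \vert w)\chi_i(w)$, where $f$ denotes the residue degree. By (ii) and (\ref{E:pullback}), the coefficient of $w'$ in $Q^*\cD_j$ is $e(w' \vert w)$ times the coefficient of $w$ in $P_i^*\cD_j$. Summing over $w'$ and using (iii), we obtain
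$$
\chi(\spc_Q(\cL_j)) = e \gamma_j = \gamma_j \neq 0
$$
for every $j$.
\end{proof}

To prove Theorem \ref{T:Generic}, choose $P_1, \ldots, P_r$ by Proposition \ref{P:one} and apply Proposition \ref{P:merge}. If $X(K) \neq \emptyset$, we first append enough copies of a rational point to get $\sum \deg P_i \equiv 1 \ (\mathrm{mod}\ N)$. \hfill $\Box$

\section{Proof of Theorem \ref{T:Main}}\label{S:Vertical}

\noindent {\bf 1. Weights.} A \emph{weight} on a projective variety $X$ over $K$ is a family of bounded, locally constant, Galois-invariant functions $\lambda_v \colon X(\overline{K}_v) \to \Q$, almost all of which are zero. For example, a vertical Cartier divisor $\cD$ on a model gives the weight $(\lambda_{\cD, v})$. Indeed, $\mathrm{div}(m) \pm \cD$ are both effective for a suitable integer $m$, so $\vert \lambda_{\cD,v} \vert \leqslant v(m)$.

Given a weight and $P \in X(L)$, the right-hand side of (\ref{E:pullback}) defines an element $\fa(P) \in \Div(L) \otimes \Q$. We call the weight \emph{principal} if $\fa(P)$ is the divisor of an element of $L^{\times}$ for all $L$ and $P$. A weight restricts to subvarieties. It also induces a weight on $X_{K'}$, with the same divisors $\fa(P)$, for every finite extension $K'/K$.

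For a closed point $P$, put
$$
\fN(P) = N_{K(P)/K}\, \fa(P) = \sum_v \Big( \sum_{x \in P(\overline{K}_v)} \lambda_v(x) \Big) \cdot v,
$$
and extend $\fN$ to zero-cycles by linearity. The next lemma is a second use of the finiteness of units modulo powers.

\begin{lemma}\label{L:generator}
Let $\lambda$ be a principal weight on a curve $C$ of genus $g$ over $K$. Let $\ell$ be a prime, and let $Z$ be an effective divisor of degree $d > 4\ell g$. Let $\Sigma$ be the set of places $v$ of good reduction with $\overline{Z} \in \ell\,\Pic(C_v)$. Then $\fN(Z) = (c)$ for some $c \in K^{\times}$ that is an $\ell$th power in $K_v$ for almost all $v \in \Sigma$.
\end{lemma}
\begin{proof}
The divisor $\fN(Z)$ is principal, and its generators fall into finitely many classes modulo $K^{\times \ell}$. Suppose the lemma fails. Then to each class $c$ we can assign a place $v_c \in \Sigma$ at which $c$ is not an $\ell$th power. We may take these places distinct, prime to $\ell$, and such that $\lambda_{v_c} = 0$.

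At $v_c$ we have $\overline{Z} \sim \ell E$, and $E$ can be taken effective because $d/\ell \geqslant g$. Lemma \ref{L:ram} then gives a nonempty open set of sections of $\cO(Z)$ over $K_{v_c}$ whose zero schemes are reduced and $\ell$-ramified. By weak approximation, choose $s \in H^0(C, \cO(Z))$ that lies in all these open sets and is close to the canonical section at each $v$ with $\lambda_v \neq 0$.

The zero scheme of $s$ is $Z' = \Spec A$, where $A$ is \'etale and $\ell$-ramified at every $v_c$. Since the $\lambda_v$ are locally constant, the continuity of roots gives $\fN(Z') = \fN(Z)$. Choose $a \in A^{\times}$ whose divisor on each factor $K(P)$ is $\fa(P)$. Then $c = N_{A/K}(a)$ generates $\fN(Z)$. As $a$ is a unit above $v_c$, Lemma \ref{L:norm} shows that $c$ is an $\ell$th power at $v_c$, a contradiction.
\end{proof}

For $\fa \in \Div(K) \otimes \Q$, let $\fa_L$ denote its image in $\Div(L) \otimes \Q$.

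\begin{prop}\label{P:constant}
For a principal weight on a projective variety $X$, there is $\fa \in \Div(K) \otimes \Q$ such that $\fa(P) = \fa_L$ for all $L$ and all $P \in X(L)$.
\end{prop}
\begin{proof}
We must show that each $\lambda_v$ is constant on algebraic points. So it suffices to prove that $\fa(P_0) = \fa(P_1)$ for any two points defined over the same number field. We rename this field $K$, and choose a curve $C$ through $P_0$ and $P_1$. Let $g$ be its genus.

Let $Z_0 \sim Z_1$ be effective divisors on $C$ of degree $> 4g$, and let $\ell$ be a prime. The divisor $Z = (\ell - 1)Z_0 + Z_1$ is equivalent to $\ell Z_0$. By Lemma \ref{L:generator} and (Ch), $\fN(Z)$ is the divisor of an $\ell$th power. Therefore $\fN(Z_1) - \fN(Z_0) \in \ell\,\Div(K)$. As $\ell$ is arbitrary, $\fN(Z_0) = \fN(Z_1)$. Thus $\fN$ vanishes on principal divisors of $C$.

For every integer $j$, the divisor $j(P_1 - P_0) + gP_0$ is equivalent to an effective divisor of degree $g$. Since the $\lambda_v$ are bounded, the coefficients of $j(\fa(P_1) - \fa(P_0))$ are bounded independently of $j$. So they vanish.
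\end{proof}

\noindent {\bf 2. Avoiding capitulation.} We say that $\fa \in \Div(K) \otimes \Q$ \emph{survives} in $L$ if $\fa_L$ is not the divisor of an element of $L^{\times}$.

\begin{prop}\label{P:survive}
Let $X$ be a projective variety over $K$. If $\fa$ survives in $K$, then it survives in some finite extension $L$ with $X(L) \neq \emptyset$.
\end{prop}

The quotient of $\Div(K) \otimes \Q$ by the principal divisors is a torsion group. Replacing $\fa$ by a multiple, we may assume that its order in this quotient is a prime $\ell$. Taking norms, we see that $\fa$ then survives in every extension of degree prime to $\ell$. We begin with a special case.

\begin{lemma}\label{L:core}
The proposition holds if $X$ has a closed point whose degree is not divisible by $\ell^2$.
\end{lemma}
\begin{proof}
Assume that $\fa$ survives in no field over which $X$ has a point. Then the degree of the given point is divisible by $\ell$ exactly once. Let $C$ be a curve through this point, with genus $g$ and Jacobian $J$. A suitable multiple of the point is an effective divisor $Z_0$ of degree $d > 4\ell g$, with $d/\ell$ prime to $\ell$.

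Replace $K$ by the fixed field of a Sylow $\ell$-subgroup of $\Ga(K(J[\ell], \mu_{\ell})/K)$. Then $\fa$ still survives in $K$, we have $\mu_{\ell} \subset K$, and $K_1 = K(J[\ell])$ has $\ell$-power degree over $K$.

Let $W = \Sym^d C$. This is a projective variety with the rational point $Z_0$. Let $W' \to W$ be the pullback of multiplication by $\ell$, viewed as a map $\mathbf{Pic}^{d/\ell}_C \to \mathbf{Pic}^{d}_C$. It is a torsor under $J[\ell]$. Since $d > 2g - 2$, the scheme $W'$ is geometrically a projective bundle over $\mathbf{Pic}^{d/\ell}_C$, so it is geometrically integral. Hence $W'_{K_1} \to W$ is a Galois \'etale covering whose group
$$
\cG = J[\ell] \rtimes \cG_0, \qquad \cG_0 = \Ga(K_1/K),
$$
is an $\ell$-group. The covering $W'$ corresponds to the subgroup $\cG_0$.

Let $\Phi$ be the set of characters $\phi \colon \cG \to \mu_{\ell}$ that are nontrivial on $J[\ell]$. Each $\phi \in \Phi$ defines a $\mu_{\ell}$-torsor on $W$, i.e. a line bundle $T_{\phi}$ with a trivialization of $T_{\phi}^{\otimes \ell}$. This torsor is geometrically nontrivial and $W$ is projective, so $T_{\phi}$ is nontrivial.

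Write each $T_{\phi}$ as a difference of very ample bundles, and normalize the closure of $W$ in the corresponding product of projective spaces over $\cO_K$. This gives a model of $W$ on which every $T_{\phi}$ extends to a line bundle $\mathscr{T}_{\phi}$. Choose a finite set $S$, containing the support of $\fa$, such that the trivializations extend over $\cO_{K,S}$.

By Theorem \ref{T:Generic}, there are an extension $K'/K$ of degree prime to $\ell$ and a point $Z \in W(K')$ such that $\spc_Z(\mathscr{T}_{\phi}) \neq 0$ in $\Cl_S(K')$ for all $\phi \in \Phi$. (If $\Phi$ is empty, take $K' = K$ and $Z = Z_0$.) Let
$$
\rho \colon \Ga(\overline{K}/K') \longrightarrow \cG
$$
describe the fiber of $W'_{K_1} \to W$ at $Z$. For $\phi \in \Phi$, the character $\phi\rho$ is the Kummer character of an element whose divisor outside $S$ is $\ell$ times a representative of $\pm\spc_Z(\mathscr{T}_{\phi})$. Consequently,
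\begin{equation}\label{E:notunit}
\phi\rho \ \text{is not the Kummer character of an $S$-unit of $K'$} \qquad (\phi \in \Phi).
\end{equation}
In particular, $\phi\rho \neq 1$ for $\phi \in \Phi$. The same is true for the other nontrivial characters $\cG \to \mu_{\ell}$, because $K'$ and $K_1$ are linearly disjoint over $K$. A proper subgroup of an $\ell$-group lies in a normal subgroup of index $\ell$, so $\rho$ is surjective. The fiber of $W'$ at $Z$ is therefore the spectrum of a field $K''$, namely the fixed field of $\rho^{-1}(\cG_0)$.

Now regard $Z$ as an effective divisor on $C_{K'}$. By our assumption, the constant weight given by the coefficients of $\fa$ is principal. Lemma \ref{L:generator} yields $c \in K'^{\times}$ with $(c) = d\fa_{K'}$ that is an $\ell$th power at almost all $v \in \Sigma$.

Almost every place $v$ of $K'$ that has an extension of degree one to $K''$ lies in $\Sigma$. Indeed, the class of $\overline{Z}$ is then $\ell$ times a rational point of the Picard scheme of $C_v$, and over a finite field such a point is the class of a divisor. The places of $K''$ of degree one over $K'$ have density one. So $c$ is an $\ell$th power in $K''$, by (Ch). On the other hand, $c$ is not an $\ell$th power in $K'$, since $(d/\ell)\fa$ survives in $K'$.

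The Kummer character of $c$ is thus nontrivial, and it is trivial on $\rho^{-1}(\cG_0)$. So it equals $\phi\rho$ for a nontrivial character $\phi$ that is trivial on $\cG_0$. Such a $\phi$ belongs to $\Phi$. Since $c$ is an $S$-unit, this contradicts (\ref{E:notunit}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:survive}]
Let $C \subset X$ be a curve. Consider all pairs consisting of a finite extension $K'/K$ in which $\fa$ survives and a closed point $P$ of $C_{K'}$. Choose a pair for which the $\ell$-adic valuation $k$ of $d = [K'(P) : K']$ is minimal. If $k = 0$, we can take $L = K'(P)$.

Suppose $k \geqslant 1$, and put $j = \ell^{k-1}$. The $j$-element subsets of the set of geometric points of $P$ form a zero-cycle on $\Sym^j C_{K'}$ of degree
$$
\binom{d}{j} = \frac{d}{j} \prod_{i=1}^{j-1} \frac{d-i}{i}.
$$
This number is divisible by $\ell$ exactly once. So $\Sym^j C_{K'}$ has a closed point of degree not divisible by $\ell^2$. By Lemma \ref{L:core}, $\fa$ survives in an extension $K''/K'$ over which $C$ has an effective divisor of degree $j$. Some point of this divisor has degree not divisible by $\ell^k$, contradicting the minimality of $k$.
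\end{proof}

\noindent {\bf 3. Conclusion of the proof.} If $\dim X = 0$, then $\cX$ is the spectrum of a ring of integers and the theorem is clear. Otherwise, let $K$ be the algebraic closure of $\Q$ in the function field of $\cX$. By Chow's lemma and resolution of singularities in characteristic zero, there is a birational morphism $X' \to X$ with $X' \subset \mathbb{P}^m_K$ a projective variety. Let $\cX'$ be the normalization of the closure of its graph in $\mathbb{P}^m_{\cX}$. The map $\cX' \to \cX$ is proper and birational and $\cX$ is normal, so $\Pic(\cX) \to \Pic(\cX')$ is injective. If a bundle specializes nontrivially at an $L$-point of $X'$, it does so at the closed point of $X$ below it. We may therefore assume that $X$ is a projective variety.

Let $\cL \in \Pic(\cX)$ have trivial specialization at every point. We claim that $\cL$ is trivial. By Proposition \ref{P:one}, $\cL = \cO(\cD)$ with $\cD$ vertical, and the weight of $\cD$ is principal. By Proposition \ref{P:constant}, there is $\fa$ with $P^*\cD = \fa_L$ for all $P \in X(L)$. By Proposition \ref{P:survive}, $\fa = (c)$ for some $c \in K^{\times}$. Replacing $\cD$ by $\cD - \mathrm{div}(c)$, we may assume that $P^*\cD = 0$ for all $P$.

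Suppose that $\cD \neq 0$. Since $\cX$ is normal, $\cD$ is nonzero as a Weil divisor. Choose a closed point $x$ that lies on exactly one of its components, and let $p$ be the residue characteristic of $x$. By normality, one of $\pm\cD$ has a local equation at $x$ that lies in the maximal ideal of $\cO_{\cX, x}$. A maximal ideal of $\cO_{\cX, x}[1/p]$ defines a one-dimensional horizontal subscheme through $x$, i.e. a closed point $P \in X$ whose closure contains $x$. Then $P^*\cD \neq 0$, a contradiction. This proves the claim.

Thus each $\cL_j$ has a nontrivial specialization at some closed point $P_j$. Given a nonempty open subset of $X$, choose a closed point $P_{r+1}$ in it and apply Proposition \ref{P:merge} with $S = \emptyset$. The closed point below $Q$ lies in this open subset and has the required property. \hfill $\Box$

\vskip2mm

\addtocounter{thm}{1}

\noindent {\bf Remark 4.5.} Normality cannot be dropped. If $\cX$ is the spectrum of a nonmaximal order in a number field $K$, then every $\spc_P$ factors through the map $\Pic(\cX) \to \Cl(K)$, which need not be injective.

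\section{Some applications}\label{S:Appl}

The Picard group of an arithmetic variety is finitely generated (see \cite{Kahn}), so its torsion subgroup is finite. Theorem \ref{T:Main} therefore has the following consequence.

\begin{cor}\label{C:orders}
Let $\cX$ be an arithmetic variety.

{\rm (1)} There is a Zariski-dense set of closed points $P \in X$ for which $\spc_P$ is injective on the torsion subgroup of $\Pic(\cX)$.

{\rm (2)} If $\cL \in \Pic(\cX)$ has infinite order, then the orders of the ideal classes $\spc_P(\cL)$ are unbounded.
\end{cor}
\begin{proof}
For (1), apply the theorem to the nonzero torsion elements. For (2), apply it to $\cL, \cL^{\otimes 2}, \ldots, \cL^{\otimes r}$ with $r$ arbitrary.
\end{proof}

For line bundles pulled back from the base we obtain a statement that does not mention models.

\begin{cor}\label{C:capitulation}
Let $V$ be a geometrically integral scheme of finite type over a number field $K$. Then there is a finite extension $L/K$ such that $V(L) \neq \emptyset$ and $\Cl(K) \to \Cl(L)$ is injective.
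\end{cor}
\begin{proof}
Let $\cX$ be an arithmetic variety whose generic fiber is birational to $V$ over $K$. Since $H^0(\cX, \cO_{\cX}) = \cO_K$, the map $\Cl(K) \to \Pic(\cX)$ is injective. Apply Theorem \ref{T:Main} to the images of the nonzero classes, choosing $P$ in an open subset common to $X$ and $V$.
\end{proof}

Recall that a field $\Omega$ is \emph{pseudo-algebraically closed} if every geometrically integral $\Omega$-scheme of finite type has an $\Omega$-point. Every ideal of a number field becomes principal in $\overline{\Q}$, but the analogous statement for these fields fails.

\begin{cor}\label{C:PAC}
Every number field $K$ has a pseudo-algebraically closed algebraic extension $\Omega$ such that no nonprincipal ideal of $\cO_K$ becomes principal in the ring of integers of $\Omega$.
\end{cor}
\begin{proof}
Over a number field there are only countably many schemes of finite type, up to isomorphism. Using Corollary \ref{C:capitulation} and a diagonal enumeration, build a tower $K = K_0 \subset K_1 \subset \cdots$ of number fields such that each map $\Cl(K_i) \to \Cl(K_{i+1})$ is injective, and every geometrically integral $K_i$-scheme of finite type acquires a point in some $K_j$. The union $\Omega$ is pseudo-algebraically closed. A generator over $\Omega$ of an ideal of $\cO_K$ would lie in some $K_i$, so the ideal would already be principal in $K$.
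\end{proof}

\end{document}
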